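# Autoequivalences of Calabi–Yau 3-folds via spherical sheaves: the full symplectic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every smooth projective Calabi–Yau 3-fold, each automorphism of the numerical Grothendieck group preserving the Euler form is induced by an autoequivalence of the derived category. We deduce that every homomorphism of positive volume, outside finitely many orbits, is the central charge of a Bridgeland stability condition. We also show that, for one fixed primitive class and one fixed generic central charge, the moduli spaces of all primitive classes in all chambers of positive volume occur, and so do their Donaldson–Thomas invariants. The autoequivalences come from isolated points of Noether–Lefschetz loci.

## 1 Introduction

### 1.1 Motivation

Let $X$ be a smooth projective Calabi–Yau 3-fold over $\mathbb C$, so that
$$\omega_X\cong\mathcal O_X,\qquad H^1(X,\mathcal O_X)=0 .$$
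Toda [To] used Bridgeland's equivalence [Br1] to compare Donaldson–Thomas (DT) invariants across a flop. His argument has two steps. He first computes the action of the equivalence on numerical classes. He then joins two limiting stability conditions by a path and crosses the walls on it. Related methods give Calabrese's flop formula [Ca] and the crepant resolution formula [BCR].

Extending this program to all derived equivalences raises three questions.

1. Which maps on numerical classes are induced by equivalences?
2. Which central charges belong to stability conditions?
3. How far is a DT invariant determined by its class and the central charge?

For every $X$, we answer the first question completely. For central charges of positive volume, we answer the second up to finitely many orbits, and the third for primitive classes and generic central charges.

### 1.2 Autoequivalences

Let $N(X)$ be the Grothendieck group of $X$ modulo the kernel of the Euler form $\chi$. This form is skew-symmetric, and $N(X)$ has rank $2\rho+2$, where $\rho$ is the Picard number. There is a homomorphism
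$$\operatorname{Aut}D^b(X)\longrightarrow \operatorname{Sp}(N(X)). \tag{1}$$

For K3 surfaces, the image of the analogous map was determined by Huybrechts, Macrì and Stellari [HMS], completing work of Mukai, Orlov and others. It is the group predicted by mirror symmetry.

For the quintic 3-fold, the mirror monodromy group is generated by tensoring with $\mathcal O_X(1)$ and the spherical twist along $\mathcal O_X$. Brav and Thomas [BT] proved that it has infinite index in $\operatorname{Sp}_4(\mathbb Z)$. Rigid rational curves give further twists [ST]. However, a general theorem cannot rest on these, since some Calabi–Yau 3-folds contain no rational curves.

### 1.3 Stability conditions and DT invariants

Let $\operatorname{Stab}(X)$ be the space of Bridgeland stability conditions [Br2] with the support property on $N(X)$. Taking the central charge gives a local homeomorphism
$$\pi\colon \operatorname{Stab}(X)\to \operatorname{Hom}(N(X),\mathbb C).$$
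Every $Z$ in the target can be written uniquely as $Z=\chi(x,-)+i\chi(y,-)$ with $x,y\in N(X)_{\mathbb R}$. We put
$$\operatorname{vol}(Z)=\chi(y,x),\qquad \mathcal P^+=\{Z:\operatorname{vol}(Z)>0\}.$$
For $\omega$ ample, the large volume charge
$$Z_{B,\omega}(E)=-\int_X e^{-B-i\omega}\operatorname{ch}(E)\sqrt{\operatorname{td}_X}$$
has volume $\frac23\omega^3$, so it lies in $\mathcal P^+$.

Stability conditions are now known to exist on $X$ ([Li], [GRRZ], [OA]). For K3 surfaces, Bridgeland [Br3] described the image of the main component under $\pi$. We know of no corresponding result for an arbitrary Calabi–Yau 3-fold.

For $\sigma\in\operatorname{Stab}(X)$ and $v\in N(X)$, let $\mathcal M_\sigma(v)$ be the stack of $\sigma$-semistable objects of class $v$ and a fixed phase. When it is a $\mathbb G_m$-gerbe over an algebraic space of finite type, $\mathrm{DT}_\sigma(v)$ is the Euler characteristic of that space weighted by the Behrend function [Be].

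### 1.4 Main result

**Theorem 1.1.** *For every smooth projective Calabi–Yau 3-fold $X$, the homomorphism (1) is surjective. More precisely, $\operatorname{Sp}(N(X))$ is generated by the spherical twists along line bundles on $X$ and along spherical sheaves which are line bundles on smooth surfaces in $X$.*

Thus neither the cubic form, nor $c_2(X)$, nor the curve counting invariants restrict the numerical action of an equivalence.

**Corollary 1.2.**

(i) *Every primitive class in $N(X)$ is the class of a spherical object.*

(ii) *If $X$ and $X'$ are derived equivalent Calabi–Yau 3-folds, then every isometry $N(X')\to N(X)$ is induced by an equivalence.*

(iii) *Suppose the only Hodge isometries of $H^3(X,\mathbb Q)$ are $\pm1$. Then the image of $\operatorname{Aut}D^b(X)$ in $\operatorname{GL}(H^*(X,\mathbb Q))$ is $\operatorname{Sp}(N(X))\times\{\pm1\}$.*

(iv) *There are non-birational Calabi–Yau 3-folds related by an equivalence which induces an isomorphism of graded rational cohomology rings, compatible with Hodge structures and Chern classes.*

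Part (iv) contrasts with K3 surfaces, where an equivalence preserving the codimension filtration already forces an isomorphism [LO].

The next theorem addresses the second question.

**Theorem 1.3.** *The set $\mathcal P^+\setminus\pi(\operatorname{Stab}(X))$ is a finite union of orbits of $\operatorname{GL}_2^+(\mathbb R)\times\operatorname{Sp}(N(X))$. For each $Z$ in this set, one of the following holds:*

- *$Z(N(X))$ is a lattice in $\mathbb C$;*
- *$\rho=1$, and $Z(N(X)_{\mathbb Q})$ is stable under multiplication by a real quadratic field.*

In particular, if $\rho\ge2$, then every $Z$ of positive volume with non-discrete image is a central charge.

For the third question, let $v\in N(X)$ be primitive. We call $Z\in\mathcal P^+$ *generic for $v$* if $Z(v)\neq0$ and
$$Z(u)\notin\mathbb R\,Z(v)\quad\text{for all }u\in N(X)\setminus\mathbb Zv\text{ with }\chi(u,v)=0 .$$
This excludes only countably many real hypersurfaces.

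**Theorem 1.4.** *Let $v,w\in N(X)$ be primitive, and let $Z\in\mathcal P^+$ be generic for $v$. Let $\mathcal U\subset\pi^{-1}(\mathcal P^+)$ be a non-empty open set. Then there are $\tau\in\mathcal U$, a stability condition $\sigma$ with central charge exactly $Z$, and an autoequivalence inducing an isomorphism*
$$\mathcal M_\tau(w)\cong\mathcal M_\sigma(v).$$
*In particular, $\mathrm{DT}_\sigma(v)=\mathrm{DT}_\tau(w)$ whenever the latter is defined.*

Taking $\mathcal U$ inside a chamber for $w$, we see that every such chamber moduli space occurs for the single pair $(Z,v)$.

**Corollary 1.5.** *Let $Z$ be generic for a primitive class $v$.*

(i) *There is $\sigma$ with central charge $Z$ such that $\mathcal M_\sigma(v)=\emptyset$.*

(ii) *For every Calabi–Yau 3-fold $X'$ derived equivalent to $X$, there are $\sigma$ with central charge $Z$ and an equivalence $D^b(X')\to D^b(X)$ taking all skyscraper sheaves to $\sigma$-stable objects of class $v$.*

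*This applies to $v=[\mathcal O_x]$ and $Z=Z_{B,\omega}$ with $(B,\omega)$ very general.*

So a comparison of DT invariants under a general equivalence cannot depend only on classes and central charges. Further information, such as the path in [To], is indispensable.

We do not prove a transformation formula for general equivalences. We also do not determine the connected components containing the stability conditions above, the exceptional orbits in Theorem 1.3, or whether charges of negative volume occur.

### 1.5 Outline of the proof

A line bundle on a smooth ample surface $S\subset X$ is a spherical sheaf on $X$ when $S$ is a reduced isolated point of the corresponding Noether–Lefschetz locus. Voisin [Vo1] showed that such points are abundant, and used them to prove the integral Hodge conjecture for $X$. Her infinitesimal theorem is our geometric input.

Using isotropic vectors in the vanishing lattice of $S$, we find three spherical sheaves with any prescribed curve class and with consecutive Euler characteristics. Suitable products of their twists act on $N(X)$ as the transvection along the class of a point. From this we obtain the transvections along all curve classes, and then the whole symplectic group. This step is elementary, and is in the spirit of Janssen's work on vanishing lattices [Ja].

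Theorems 1.3 and 1.4 follow because the image of $\pi$ is now an open set invariant under an arithmetic group. The use of Ratner's theorem here is taken from Kapovich's treatment of periods of abelian differentials [Ka]; see also [CDF]. Theorem 1.3 is an analogue of Haupt's theorem on such periods.

### 1.6 Content of the paper

Section 2 collects the results we use. Section 3 constructs the spherical sheaves. Section 4 proves Theorem 1.1 and Corollary 1.2. Section 5 treats stability conditions. Two technical lemmas are proved in Section 6.

### 1.7 Notation and convention

We write $N=N(X)$, $o=[\mathcal O_X]$ and $p=[\mathcal O_x]$ for $x\in X$, so that $\chi(o,p)=1$. The symbol $v^\perp$ refers to $\chi$. Integral cohomology is always taken modulo torsion.

## 2 Preliminaries

### 2.1 The numerical Grothendieck group

By Serre duality $H^2(X,\mathcal O_X)=0$, so every class in $H^2(X,\mathbb Z)$ is a divisor class. By hard Lefschetz and Riemann–Roch, the Chern character embeds $N$ as a lattice in $H^{\mathrm{ev}}(X,\mathbb Q)$. Put
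$$N_1=\{c\in N:\operatorname{rk}c=0,\ c_1(c)=0\}.$$
For $a\in N$ and $c\in N_1$, Riemann–Roch gives
$$\chi(a,c)=\operatorname{rk}(a)\operatorname{ch}_3(c)-c_1(a)\cdot\operatorname{ch}_2(c). \tag{2}$$
Hence $N_1$ is isotropic, and $p^\perp$ consists of the classes of rank zero. Taking line bundles for $a$ and using Poincaré duality, we get
$$(\operatorname{ch}_2,\operatorname{ch}_3)\colon N_1\hookrightarrow H^4(X,\mathbb Z)\oplus\mathbb Z,\qquad (\operatorname{rk},c_1)\colon N/N_1\cong\mathbb Z\oplus H^2(X,\mathbb Z). \tag{3}$$

### 2.2 Spherical twists and transvections

An object $E\in D^b(X)$ is *spherical* if $\operatorname{Ext}^*(E,E)\cong\mathbb C\oplus\mathbb C[-3]$. Line bundles on $X$ are spherical. By Seidel and Thomas [ST], a spherical object of class $v$ defines an autoequivalence, its twist. The twist acts trivially on $H^3(X,\mathbb Q)$, and it acts on $N$ by
$$T_v(x)=x-\chi(v,x)v .$$
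Note that $gT_vg^{-1}=T_{gv}$ for $g\in\operatorname{Sp}(N)$.

For $v\in N$, $u\in v^\perp\otimes\mathbb R$ and $k\in\mathbb R$, define a symplectic automorphism of $N_{\mathbb R}$ by
$$E_v(u,k)(x)=x-\chi(u,x)v-\chi(v,x)u-k\chi(v,x)v .$$
Direct substitution gives
$$
\begin{aligned}
&E_v(0,1)=T_v,\qquad E_v(u,1)=T_{u+v}T_u^{-1},\qquad E_v(u+tv,k)=E_v(u,k+2t),\\
&E_v(u,k)\,E_v(u',k')=E_v\bigl(u+u',\,k+k'-\chi(u,u')\bigr).
\end{aligned}\tag{4}
$$

### 2.3 Voisin's theorem

Let $S\subset X$ be a smooth ample divisor with Kodaira–Spencer map $\kappa\colon H^0(N_{S/X})\to H^1(T_S)$. For $\lambda\in H^1(S,\Omega_S)$, define
$$\mu_\lambda\colon H^0(S,N_{S/X})\to H^2(S,\mathcal O_S),\qquad s\mapsto\kappa(s)\cdot\lambda .$$
Since $N_{S/X}\cong\omega_S$, the source and target have the same dimension.

**Theorem 2.1** ([Vo1, Proposition 2]). *There is an ample divisor $H$ on $X$ such that, for every sufficiently large $n$, a general $S\in|nH|$ carries a class $\lambda\in H^1(S,\Omega_S)$ with $\mu_\lambda$ surjective.*

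### 2.4 Stability conditions

The universal cover $\widetilde{\operatorname{GL}}{}_2^+(\mathbb R)$ acts on $\operatorname{Stab}(X)$ without changing the semistable objects. An autoequivalence inducing $g$ on $N$ takes a stability condition with central charge $Z$ to one with central charge $Z\circ g^{-1}$.

For each class $w$ there is a locally finite set of walls, and the stable and semistable objects of class $w$ are constant in each chamber. Stability of a fixed object is an open condition. See [Br3, Section 9] and [BM, Proposition 3.3].

**Theorem 2.2** ([OA]). *There is a point of $\operatorname{Stab}(X)$ with central charge $Z_{B,\omega}$, for some $B$ and some ample $\omega$, for which all skyscraper sheaves are stable.*

**Remark 2.3.** The non-emptiness of $\operatorname{Stab}(X)$ is also proved in [GRRZ], building on [Li]. With only that input, our proof gives Theorem 1.3 for at least one of the two signs of the volume. Theorem 1.1 uses no stability conditions.

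### 2.5 Homogeneous dynamics

The following is a standard consequence of Ratner's orbit closure theorem [Ra] and the equidistribution of closed orbits ([MS]; see also [EMV, Section 1]).

**Theorem 2.4.** *Let $G=\operatorname{Sp}_{2g}(\mathbb R)$. Let $L\subset G$ be a connected semisimple subgroup without compact factors, which is maximal among proper connected Lie subgroups. Then every proper closed $L$-invariant subset of $\operatorname{Sp}_{2g}(\mathbb Z)\backslash G$ is a finite union of closed $L$-orbits, each carrying a finite invariant measure.*

We also use two classical facts.

- (Hedlund [He].) The $\operatorname{SL}_2(\mathbb Z)$-orbit of a vector in $\mathbb R^2$ with $\mathbb Q$-linearly independent coordinates is dense.
- (L. Green [AGH].) A one-parameter translation flow on a compact nilmanifold is minimal if the induced flow on the maximal torus quotient is minimal.

## 3 Spherical sheaves on surfaces

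Fix $H$ as in Theorem 2.1, and let $D=nH$ with $n$ sufficiently large. Let $i\colon S\hookrightarrow X$ be a general member of $|D|$.

### 3.1 A criterion

**Lemma 3.1.** *Let $j\colon S'\hookrightarrow X$ be a smooth ample divisor, and let $\mathcal L$ be a line bundle on $S'$ with $\mu_{c_1(\mathcal L)}$ injective. Then $j_*\mathcal L$ is spherical.*

*Proof.* The sheaf $j_*\mathcal L$ is simple. By Serre duality, it suffices to show that every flat deformation $\mathcal E$ of it over $\mathbb C[\epsilon]/(\epsilon^2)$ is trivial.

By Nakayama's lemma, $\mathcal E$ is locally cyclic. Its annihilator therefore defines a flat deformation $S'_\epsilon$ of $S'$ in $X$, on which $\mathcal E$ is a line bundle. Let $s\in H^0(N_{S'/X})$ be the class of $S'_\epsilon$.

The obstruction to extending $\mathcal L$ to $S'_\epsilon$ is $\kappa(s)\cdot c_1(\mathcal L)$ [Se, Theorem 3.3.11]. It vanishes, so $s=0$. Thus $\mathcal E$ is a deformation of $\mathcal L$ on the fixed surface $S'$. It is trivial because $H^1(\mathcal O_{S'})=0$ by the Lefschetz theorem. ∎

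### 3.2 An open cone of rigid classes

Put $V=H^2(S,\mathbb Z)$, and let $V_0\subset V$ be the orthogonal complement of $i^*H^2(X,\mathbb Z)$. Equivalently, $V_0$ is the kernel of $i_*\colon V\to H^4(X,\mathbb Z)$. By hard Lefschetz,
$$V_{\mathbb R}=V_{0,\mathbb R}\oplus i^*H^2(X,\mathbb R). \tag{5}$$
Let $\mathbb B\subset|D|$ be a small ball around $S=S_0$, parametrizing smooth surfaces $S_b$. We identify each $H^2(S_b,\mathbb Z)$ with $V$.

The next lemma is M. Green's density argument, as used in [Vo1].

**Lemma 3.2.** *There is an open cone $C\subset V_{\mathbb R}$ which meets $V_0$ and has the following property. Each $\gamma\in C\cap V$ is the first Chern class of a line bundle on some $S_b$ whose direct image on $X$ is spherical.*

*Proof.* For $b\in\mathbb B$ and $\gamma\in V_{\mathbb R}$, let $F(b,\gamma)\in H^2(\mathcal O_{S_b})$ be the $(0,2)$-part of $\gamma$. For fixed $\gamma$, this is a holomorphic section of a vector bundle on $\mathbb B$.

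Since $H^1(\mathcal O_X)=0$, we have $T_b\mathbb B=H^0(N_{S_b/X})$. At a zero of $F$, the class $\gamma$ has type $(1,1)$ on $S_b$. By Griffiths' formula, the derivative $\partial_bF$ there is $\mu_\gamma$ up to sign [Vo2, Section 5.3].

Let $C$ be the set of $\gamma$ for which there is $b\in\mathbb B$ with $F(b,\gamma)=0$ and $\mu_\gamma$ invertible on $S_b$. This is a cone, and it is open by the implicit function theorem.

By Theorem 2.1, $\det\mu_\lambda$ is a non-zero polynomial on $H^{1,1}(S)$. It does not vanish on all real classes, so $C\neq\emptyset$.

Since $H^{0,2}(X)=0$, we have $F(b,i^*\alpha)=0$ for all $b$ and all $\alpha\in H^2(X,\mathbb R)$. So $C$ is invariant under translation by $i^*H^2(X,\mathbb R)$. By (5), it meets $V_{0,\mathbb R}$ in a non-empty open cone, and hence it meets $V_0$.

The last assertion follows from the Lefschetz $(1,1)$ theorem and Lemma 3.1. ∎

### 3.3 Consecutive Euler characteristics

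Let $U$ be the even unimodular hyperbolic plane. The following lemma is proved in Section 6.

**Lemma 3.3.** *For $n$ sufficiently large, $V_0$ has an orthogonal direct summand $U\oplus U$.*

**Proposition 3.4.** *Let $n$ be sufficiently large. For every $\beta\in H^4(X,\mathbb Z)$ there is $u\in N$ with*
$$u-[\mathcal O_S]\in N_1,\qquad \operatorname{ch}_2(u-[\mathcal O_S])=\beta,$$
*such that $u$, $u+p$ and $u+2p$ are classes of spherical sheaves. These sheaves are line bundles on smooth members of $|nH|$.*

*Proof.* Choose $\delta\in C\cap V_0$. Let $e_1,f_1,e_2,f_2$ be the standard basis of $U\oplus U\subset V_0$. There are coprime integers $m_1,m_2$ such that $e=m_1e_1+m_2e_2$ is orthogonal to $\delta$. Then $e^2=0$, and $e\cdot f=1$ for some $f\in\mathbb Zf_1+\mathbb Zf_2$.

By the Lefschetz hyperplane theorem, there is $\gamma_0\in V$ with $i_*\gamma_0=\beta$. After adding a multiple of $f$, we may assume $\gamma_0\cdot e=1$.

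Put $\gamma=\gamma_0+m\delta$. Since $C$ is an open cone containing $\delta$, for $m\gg0$ we have
$$\gamma+te\in C\qquad(t=0,1,2).$$
Lemma 3.2 gives line bundles $\mathcal L_t$ with these Chern classes on surfaces $S_{b_t}$, all spherical on $X$.

The class $[\mathcal L_t]-[\mathcal O_S]$ lies in $N_1$, and its $\operatorname{ch}_2$ is $i_*(\gamma+te)=\beta$. We have $\gamma\cdot e=1$, $e^2=0$ and $e\cdot K_S=e\cdot i^*D=0$. Riemann–Roch on the surface gives
$$\chi(\mathcal L_t)=\chi(\mathcal O_S)+\tfrac12(\gamma+te)(\gamma+te-K_S)=\chi(\mathcal L_0)+t .$$
Hence $[\mathcal L_t]=[\mathcal L_0]+tp$, and we take $u=[\mathcal L_0]$. ∎

In particular, the first map in (3) is an isomorphism. By (2), the pairing $N/N_1\times N_1\to\mathbb Z$ is perfect. So $N$ is unimodular, and $N_1$ is a Lagrangian direct summand.

## 4 Proof of the main theorem

Let $\Delta_0\subset N$ be the set of classes of line bundles on $X$ and of the sheaves in Proposition 3.4, for all large $n$. Let $\Gamma\subset\operatorname{Sp}(N)$ be generated by the $T_v$ with $v\in\Delta_0$, and put $\Delta=\Gamma\cdot\Delta_0$. Then $T_v\in\Gamma$ for all $v\in\Delta$. We must show that $\Gamma=\operatorname{Sp}(N)$.

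By Proposition 3.4 and (3), the following holds for all large $n$.

$(*)$ *If $v\in p^\perp$ and $c_1(v)=nH$, then there is $u\in v+\mathbb Zp$ with $u,\ u+p,\ u+2p\in\Delta$.*

We write $E=E_p$ and use (4) freely.

### 4.1 The class of a point

**Lemma 4.1.** *We have $T_p\in\Gamma$.*

*Proof.* Take any $u$ as in $(*)$. Then $\Gamma$ contains $E(u,1)$ and $E(u+p,1)=E(u,3)$. Hence $T_p^2\in\Gamma$.

Apply $(*)$ to the class $2u$, with $2n$ in place of $n$. For some integer $t$, the group $\Gamma$ contains
$$E(2u+tp,1)=E(2u,2t+1).$$
It also contains $E(u,1)^2=E(2u,2)$. So $T_p^{2t-1}\in\Gamma$, and the lemma follows. ∎

### 4.2 The classes of curves

Let $U^+\subset\operatorname{Sp}(N)$ be the subgroup acting trivially on $N_1$. Put $g=\rho+1$. Take a symplectic basis $a_1,\dots,a_g,b_1,\dots,b_g$ of $N$ with $b_i\in N_1$ and $\chi(a_i,b_j)=\delta_{ij}$. The elements of $U^+$ are the maps
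$$b_j\mapsto b_j,\qquad a_j\mapsto a_j+\sum_i s_{ij}b_i,$$
where $(s_{ij})$ is a symmetric integer matrix. Two facts follow.

- $U^+$ is generated by the $T_{b_i}$ and the $T_{b_i+b_j}$ with $i\neq j$. This holds for any basis $(b_i)$ of $N_1$.
- $U^+$ acts transitively on each coset $a_j+N_1$.

**Lemma 4.2.** *We have $U^+\subset\Gamma$.*

*Proof.* Let $c\in N_1$, and fix $v$ as in $(*)$. Applying $(*)$ to $v$ and to $v+c$ gives elements $E(u,1),E(u',1)\in\Gamma$ with $u'-u\in c+\mathbb Zp$. Their quotient is $E(c,k)$ for some integer $k$. By Lemma 4.1,
$$E(c,k)\in\Gamma\qquad\text{for all }c\in N_1,\ k\in\mathbb Z .$$
Taking $k=\chi(c,o)$ gives $E(c,k)(o)=o+c$. So $o+N_1\subset\Delta$.

Now suppose $\chi(o,c)=0$. Then $T_o(o+c+p)=c+p$, so $c+p\in\Delta$. Therefore $\Gamma$ contains both $T_{c+p}$ and
$$T_c=E(c,1)^{-1}T_{c+p}.$$

Choose a basis of $N_1$ consisting of $p$ and a basis of $N_1\cap o^\perp$. We have shown that $\Gamma$ contains all the corresponding generators of $U^+$. ∎

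### 4.3 Proof of Theorem 1.1

Choose line bundles whose first Chern classes form a basis of $H^2(X,\mathbb Z)$. Together with $\mathcal O_X$, they give classes $\ell_1,\dots,\ell_g\in\Delta$ which form a basis of $N/N_1$. Take a symplectic basis as above with $a_i\in\ell_i+N_1$. By Lemma 4.2,
$$a_i+N_1\subset\Delta .$$

For $i\neq j$, we have $\chi(a_i,a_j+b_i)=1$. Hence
$$a_i+a_j+b_i=T_{a_i}^{-1}(a_j+b_i)\in\Delta .$$
Applying $T_{b_i}^{-1}\in U^+$ gives $a_i+a_j\in\Delta$.

Thus $\Gamma$ contains all $T_{a_i}$ and $T_{a_i+a_j}$, which generate the opposite unipotent group $U^-$. The group generated by $U^+$ and $U^-$ contains
$$\begin{pmatrix}0&1\\-1&0\end{pmatrix}=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix},$$
written in $g\times g$ blocks. It is classical that this matrix and $U^+$ generate $\operatorname{Sp}_{2g}(\mathbb Z)$ [Fr]. So $\Gamma=\operatorname{Sp}(N)$. ∎

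### 4.4 Proof of Corollary 1.2

(i) Since $N$ is unimodular, $\operatorname{Sp}(N)$ is transitive on primitive vectors. Apply a suitable autoequivalence to $\mathcal O_X$.

(ii) Compose any equivalence with an autoequivalence given by Theorem 1.1.

(iii) An equivalence preserves the parity of cohomology, the Mukai pairing, and the spaces $\bigoplus_{a-b=k}H^{a,b}$ [Hu, Chapter 5]. The only odd cohomology is $H^3$, so it acts there by a Hodge isometry. This gives one inclusion. The twists give $\operatorname{Sp}(N)\times\{1\}$, and the shift gives $(-1,-1)$.

(iv) By [OR] and [BCP], there are Calabi–Yau 3-folds $X$ and $X'$ which are deformation equivalent and derived equivalent, but not birational.

By (3) and Proposition 3.4, $\operatorname{ch}(N)$ is generated by $H^4(X,\mathbb Z)$, $H^6(X,\mathbb Z)$ and the classes $e^\alpha$ with $\alpha\in H^2(X,\mathbb Z)$. So parallel transport defines an isometry $N(X')\to N(X)$.

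By (ii), some equivalence acts on even cohomology as parallel transport. On $H^3$ it acts by a Hodge isometry. Since $H^1=H^5=0$, the total map is an isomorphism of graded rings. ∎

## 5 Central charges and DT invariants

To $Z=\chi(x,-)+i\chi(y,-)$ in $\mathcal P^+$ we attach the plane $P_Z=\mathbb Rx+\mathbb Ry$. This identifies $\mathcal P^+/\operatorname{GL}_2^+(\mathbb R)$ with the space $\mathcal Q$ of planes in $N_{\mathbb R}$ on which $\chi$ is non-degenerate. The identification is equivariant for $G=\operatorname{Sp}(N_{\mathbb R})$.

The group $G$ acts transitively on $\mathcal Q$, and the stabilizer of $P$ is
$$L_P=\operatorname{Sp}(P)\times\operatorname{Sp}(P^\perp).$$

### 5.1 Proof of Theorem 1.3

The set $\pi(\operatorname{Stab}(X))\cap\mathcal P^+$ is open and invariant under $\operatorname{GL}_2^+(\mathbb R)$. It is non-empty by Theorem 2.2, and invariant under $\operatorname{Sp}(N)$ by Theorem 1.1. Fix $P_0\in\mathcal Q$ and put $L=L_{P_0}$. The complement of this set then corresponds to a proper closed $L$-invariant subset of $\operatorname{Sp}(N)\backslash G$.

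The representation $\operatorname{Lie}G/\operatorname{Lie}L\cong P_0\otimes P_0^\perp$ of $L$ is irreducible. So $L$ is a maximal connected subgroup, and Theorem 2.4 applies. It shows that the complement consists of finitely many orbits. It also shows that $\Lambda=\operatorname{Sp}(N)\cap L_P$ is a lattice in $L_P$ for each exceptional plane $P=P_Z$.

By the Borel density theorem, $\Lambda$ and $L_P$ have the same commutant in $\operatorname{End}(N_{\mathbb R})$. This commutant is $\mathbb R\times\mathbb R$, acting by scalars on $P$ and on $P^\perp$. Since $\Lambda$ consists of rational matrices, its commutant $K\subset\operatorname{End}(N_{\mathbb Q})$ satisfies $K\otimes\mathbb R=\mathbb R\times\mathbb R$. Note also that $\ker Z=P^\perp$. There are two cases.

- If $K=\mathbb Q\times\mathbb Q$, then $P^\perp$ is rational. So $Z(N)$ is a lattice.
- Otherwise $K$ is a real quadratic field. Then $P$ and $P^\perp$ are Galois conjugate, so $N$ has rank 4 and $\rho=1$. The map $Z$ is $K$-linear for the embedding $K\subset\mathbb R$ given by the action on $P$. ∎

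### 5.2 Proof of Theorem 1.4

Let $\Gamma_v\subset\operatorname{Sp}(N)$ be the stabilizer of $v$. The following lemma is proved in Section 6.

**Lemma 5.1.** *If $Z$ is generic for $v$, then $\Gamma_v\cdot P_Z$ is dense in $\mathcal Q$.*

By Theorem 1.1, some autoequivalence takes $w$ to $v$. Replacing $\mathcal U$ by its image, we may assume $w=v$.

The image of $\mathcal U$ in $\mathcal Q$ is open. By Lemma 5.1, there are $\gamma\in\Gamma_v$, $\tau\in\mathcal U$ and $\tau'\in\tau\cdot\widetilde{\operatorname{GL}}{}_2^+(\mathbb R)$ such that $\tau'$ has central charge $Z\circ\gamma$.

By Theorem 1.1 again, $\gamma$ is induced by an autoequivalence $\Phi$. Then $\sigma=\Phi(\tau')$ has central charge $Z$. The stability conditions $\tau$ and $\tau'$ have the same semistable objects, and $\gamma v=v$. So $\Phi$, followed by an even shift, identifies $\mathcal M_\tau(v)$ with $\mathcal M_\sigma(v)$. ∎

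### 5.3 Proof of Corollary 1.5

(i) Take $\tau_0\in\pi^{-1}(\mathcal P^+)$ with central charge $Z_0$. There is a constant $A$ such that $\|w\|\le A|Z_\tau(w)|$ for all $\tau$ near $\tau_0$ and all classes $w$ of $\tau$-semistable objects.

Since $\operatorname{rk}N\ge4$, the kernel of $Z_0$ on $N_{\mathbb R}$ is non-zero. So there is a primitive $w$ with $\|w\|>A|Z_0(w)|$. Then $\mathcal M_\tau(w)=\emptyset$ for all $\tau$ in a neighbourhood $\mathcal U$ of $\tau_0$. Now apply Theorem 1.4.

(ii) Apply Theorem 2.2 to $X'$. Choose a chamber for the class of a point whose closure contains the resulting stability condition. Each skyscraper sheaf is stable somewhere in this chamber, and hence throughout it.

Let $\mathcal U$ be the part of this chamber of positive volume, transported to $X$ by an equivalence. Equivalences preserve $\chi$, and so they preserve the volume. Now apply Theorem 1.4, with $w$ the image of the class of a point.

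For the last assertion, let $u\in p^\perp\setminus\mathbb Zp$. Then
$$\operatorname{Im}Z_{B,\omega}(u)=\omega\cdot\bigl(\operatorname{ch}_2(u)-B\,c_1(u)\bigr)$$
is a non-zero polynomial in $(B,\omega)$, while $Z_{B,\omega}(p)=-1$. So $Z_{B,\omega}$ is generic for $p$ when $(B,\omega)$ is very general. ∎

## 6 Some technical lemmas

### 6.1 Proof of Lemma 3.3

For $\delta\in V_0$, Wu's formula gives $\delta^2\equiv\delta\cdot K_S=0\pmod 2$. So $V_0$ is even.

It is the orthogonal complement, in the unimodular lattice $V$, of a non-degenerate sublattice of signature $(1,\rho-1)$. Hence its discriminant group has at most $\rho$ generators.

Riemann–Roch and adjunction give
$$p_g(S)=\tfrac16D^3+\tfrac1{12}c_2(X)D-1,\qquad b_2(S)=D^3+c_2(X)D-2 .$$
So the signature $(t_+,t_-)$ of $V_0$ is
$$t_+=2p_g(S)=\tfrac13n^3H^3+O(n),\qquad t_-=b_2(S)-2p_g(S)-\rho=\tfrac23n^3H^3+O(n).$$

By Nikulin [Ni, Corollary 1.13.5], an even indefinite lattice splits off a copy of $U$ if its rank is at least $3$ plus the minimal number of generators of its discriminant group. Splitting off $U$ does not change the discriminant group. So for $n$ large we can apply this result twice. ∎

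### 6.2 Proof of Lemma 5.1

Choose $v^*\in N$ with $\chi(v^*,v)=1$, and let $W$ be the orthogonal complement of $\mathbb Zv+\mathbb Zv^*$ in $N$. It is a non-zero unimodular symplectic lattice, and $\operatorname{Sp}(W)\subset\Gamma_v$.

**Step 1. Coordinates on $\mathcal Q$.** By (4), the maps $E_v(a,k)$ with $(a,k)\in W_{\mathbb R}\times\mathbb R$ form a Heisenberg group $\mathcal H$. Those with $(a,k)\in W\times\mathbb Z$ form a cocompact lattice $\mathcal H_{\mathbb Z}$, which is contained in $\Gamma_v$. We have
$$E_v(a,k)v^*=v^*+a+kv .$$
So $\mathcal H$ acts transitively on the affine hyperplane $\{x:\chi(x,v)=1\}$.

For $b\in W_{\mathbb R}$, let $P_b\in\mathcal Q$ be the plane spanned by $v^*$ and $v+b$. Let $\mathcal Q^\circ\subset\mathcal Q$ be the dense open set of planes not orthogonal to $v$.

Any $P\in\mathcal Q^\circ$ has a basis $x,y$ with
$$\chi(x,v)=1,\qquad \chi(y,v)=0,\qquad \chi(x,y)=1 .$$
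Choose $h\in\mathcal H$ with $hv^*=x$. Then $h^{-1}y=v+b$ for some $b\in W_{\mathbb R}$, and so $P=hP_b$.

**Step 2. Genericity.** Since $Z(v)\ne0$, we have $P_Z\in\mathcal Q^\circ$. Write $P_Z=hP_b$ as above, so that $y\in b+\mathbb Rv$.

For $u\in W$, the condition $Z(u)\in\mathbb RZ(v)$ is equivalent to $\chi(y,u)=0$, that is, to $\chi(b,u)=0$. Genericity therefore gives $\chi(b,u)\neq0$ for all non-zero $u\in W$. In other words, the coordinates of $b$ in a basis of $W$ are linearly independent over $\mathbb Q$.

**Step 3. Density.** Let $\Omega$ be the closure of $\Gamma_v\cdot P_Z$.

The one-parameter subgroup $\varphi_t=E_v(tb,t)$ fixes $v+b$ and sends $v^*$ to $v^*+t(v+b)$. So it preserves $P_b$.

On the maximal torus quotient $W_{\mathbb R}/W$ of $\mathcal H_{\mathbb Z}\backslash\mathcal H$, it acts by translation by $tb$. This flow is minimal by Step 2. By L. Green's theorem, $\mathcal H_{\mathbb Z}\,h\,\{\varphi_t\}_{t\in\mathbb R}$ is dense in $\mathcal H$. Hence $\mathcal H\cdot P_b\subset\Omega$.

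Each $\gamma\in\operatorname{Sp}(W)$ normalizes $\mathcal H$, preserves $\Omega$, and takes $P_b$ to $P_{\gamma b}$. So $\mathcal H\cdot P_{\gamma b}\subset\Omega$ for all $\gamma\in\operatorname{Sp}(W)$.

Finally, write $W$ as an orthogonal sum of unimodular lattices of rank two. Hedlund's theorem, applied in each summand, shows that $\operatorname{Sp}(W)\,b$ is dense in $W_{\mathbb R}$. By Step 1, $\Omega$ contains $\mathcal Q^\circ$. Hence $\Omega=\mathcal Q$. ∎
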